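\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cP{\mathcal P}
\def\cG{\mathcal G}
\def\cT{\mathcal T}
\def\Sym{\textnormal{Sym}}

\begin{document}

\title{Finitely generated groups with prescribed bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $b_2,b_3,\dots$ be any sequence of non-negative integers. Then some finitely
generated group $G$ has $\dim H^n_b(G;\R)=b_n$ for every $n\ge 2$. Moreover, a
directed union of boundedly acyclic groups need not be boundedly acyclic.
\end{abstract}

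\maketitle

\section{Introduction}

In this paper we prove a realization theorem for the bounded cohomology of
discrete groups. Coefficients are always real, with the trivial action, and are
omitted from the notation. Every group has $H^0_b=\R$ and $H^1_b=0$. We show that
in the remaining degrees any finite dimensions whatsoever can be prescribed, all
at once, and that the group can be taken finitely generated (Theorem~A in
\S~\ref{main_section}).

The {\em bounded cohomological dimension} of $G$ is the supremum of those $n$ for
which $H^n_b(G)\ne 0$. It was studied by L\"oh \cite{Loeh}, whose work left open
whether it can take a value other than $0$ and $\infty$. By Theorem~A it takes
every value except $1$.

There are two main classes of groups whose bounded cohomology has been computed
in all degrees:
\begin{itemize}
\item {\em Boundedly acyclic} groups, for which $H^n_b=0$ whenever $n\ge1$. These
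include amenable groups, the group of compactly supported homeomorphisms of
$\R^n$ \cite{MM}, lamplighter groups and Thompson's group $F$ \cite{Monod}, and
groups with commuting cyclic conjugates \cite{CFLM}.
\item Certain groups acting on the circle, for which $H^*_b$ is the polynomial
ring on the Euler class. These include $\textnormal{Homeo}^+(S^1)$ \cite{MN} and
Thompson's group $T$ \cite{FLM,Monod}.
\end{itemize}
All of these have dimension $0$ or $\infty$. For some arithmetic groups, Monod
\cite{Flatmates} reduces the computation to the continuous bounded cohomology of
Lie groups, whose conjectured description would give particular examples of
finite dimension. We know of no earlier unconditional example of finite nonzero
dimension.

A second open problem, raised by Fournier-Facio, L\"oh and Moraschini \cite{FLM},
is whether a directed union of boundedly acyclic groups is boundedly acyclic.
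They prove that $H^2_b$ of such a union vanishes, and that the higher groups
vanish under a uniformity hypothesis. Theorem~B shows that the answer is no, even
for direct sums.

Our starting point is Calegari's proof \cite{Calegari} that stable commutator
length vanishes in subgroups of $\textnormal{PL}^+(I)$. There one discards an
amenable quotient, so that supports stay away from the ends of the intervals
between fixed points. One then finds a single element which displaces the
supports in all these intervals, and this produces a restricted wreath product
with $\Z$. We apply this argument to the complementary pieces of a finite set in
a densely branching tree. It shows that the pieces contribute nothing to bounded
cohomology. What remains comes from the branch points, and can be prescribed.

\subsection{Acknowledgements}
Besides \cite{Calegari}, we rely on Monod's theorem on wreath products
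\cite{Monod}. The groups of \S~\ref{tree_section} are modelled on the
kaleidoscopic groups of Duchesne, Monod and Wesolek \cite{DMW}. Other borrowed
ideas are identified in Remark~\ref{credits}.

\section{Background material}\label{background_section}

We need estimates which are uniform over families of groups. Groupoids keep track
of these automatically.

\begin{definition}
Let $\cG$ be a groupoid. Let $C^q_b(\cG)$ be the space of bounded real functions
on the $q$-simplices of its nerve, that is, on strings of $q$ composable
morphisms. The cohomology of this complex is the {\em bounded cohomology}
$H^*_b(\cG)$.
\end{definition}

For a group this is the usual definition. A family of groups is a groupoid
$\bigsqcup G_\alpha$, and a cochain on it is a {\em uniformly} bounded family of
cochains. Natural transformations give bounded chain homotopies, so equivalent
groupoids have the same bounded cohomology. In particular, if $G$ acts on $Y$,
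the action groupoid $G\ltimes Y$ may be replaced by a family of stabilizers, one
for each orbit. A bounded homomorphism to $\R$ is zero, so $H^1_b$ always
vanishes.

A subgroup $H<G$ is {\em coamenable} if $G/H$ carries a $G$-invariant mean. This
relation is transitive, and it holds if $H$ is normal with amenable quotient.

\begin{theorem}[Monod--Popa]\label{coamenable}
If $H$ is coamenable in $G$, then the restriction $H^*_b(G)\to H^*_b(H)$ is
injective.
\end{theorem}

\begin{theorem}[Monod]\label{lamplighter}
For every group $H$, the restricted wreath product $H\wr\Z$ is boundedly acyclic.
\end{theorem}

Proofs are in \cite{MP} and \cite{Monod} respectively. The lemmas in this section
are variants of known facts (compare \cite{CFLM,FLM,MR}), which we prove in the
form we need.

\begin{lemma}\label{retract}
Let $n\ge1$. If each $G_\alpha$ is a retract of $G$, and $H^n_b(G)=0$, then
$H^n_b(\bigsqcup G_\alpha)=0$.
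\end{lemma}
\begin{proof}
By the open mapping theorem there is a constant $M$ such that every bounded
$n$-cocycle $c$ on $G$ has a primitive of norm at most $M\|c\|$. Pull a cocycle
back from $G_\alpha$ to $G$, take such a primitive, and restrict it to
$G_\alpha$.
\end{proof}

The next definition isolates the structure used in \cite{Calegari}.

\begin{definition}
An element $j$ {\em displaces} a subgroup $H$ if $H$ commutes with $j^nHj^{-n}$
for all $n\ne0$. A group $N$ is {\em negligible} if it has a coamenable subgroup
$N_0$ such that every finitely generated subgroup of $N_0$ is displaced by some
element of $N$.
\end{definition}

A group with a negligible coamenable subgroup is negligible. So is any direct sum
of negligible groups. Indeed, one displaces coordinatewise, and the sum of the
subgroups $N_0$ is coamenable because each finite subproduct preserves a mean on
the coset space and the set of means is compact.

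\begin{lemma}\label{negligible}
If every $N_\alpha$ is negligible, then $H^n_b(\bigsqcup N_\alpha)=0$ for
$n\ge1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{retract}, applied to the direct sum, it suffices to treat one
negligible group $N$. Let $c$ be a bounded $n$-cocycle on $N$, and let $H$ range
over the finitely generated subgroups of $N_0$. A displacing element extends the
inclusion of $H$ to a homomorphism $H\wr\Z\to N$. Each $H\wr\Z$ is a retract of
$(\bigoplus H)\wr\Z$. By Theorem~\ref{lamplighter} and Lemma~\ref{retract}, the
cocycles $c|_H$ therefore have uniformly bounded primitives. A pointwise cluster
point of this net of primitives is a bounded primitive of $c|_{N_0}$. Now apply
Theorem~\ref{coamenable}.
\end{proof}

\begin{lemma}\label{mapping}
Let $\pi$ be a full functor between groupoids which is surjective on objects.
Suppose the kernel of $\pi$ on each isotropy group is negligible. Then $\pi$
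induces an isomorphism on $H^*_b$.
\end{lemma}
\begin{proof}
Up to equivalence, $\pi$ is a family of surjections $G_\alpha\to Q_\alpha$ with
negligible kernels $N_\alpha$. Consider the double complex of bounded invariant
functions on $\bigsqcup G_\alpha^{q+1}\times Q_\alpha^{p+1}$, with the homogeneous
coboundaries.

Fix $q$. Since $G_\alpha$ acts freely on $G_\alpha^{q+1}$, the cohomology in the
$p$ direction is concentrated in degree $0$, where it is
$C^q_b(\bigsqcup G_\alpha)$. For fixed $p$ we obtain the complex of the groupoid
$\bigsqcup G_\alpha\ltimes Q_\alpha^{p+1}$, whose isotropy groups are the
$N_\alpha$. By Lemma~\ref{negligible} its cohomology is concentrated in degree
$0$, where it is $C^p_b(\bigsqcup Q_\alpha)$.

Thus both edge maps are isomorphisms. They differ by $\pi^*$: if $c$ is a
homogeneous cocycle, the cochains
$\pm c(\pi g_0,\dots,\pi g_q,x_0,\dots,x_p)$ form a primitive for the difference
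of the images of $c$ and $\pi^*c$.
\end{proof}

\begin{lemma}\label{Kunneth}
Suppose $H^q_b(\Lambda)$ is finite dimensional for all $q$. Then its seminorm is
a norm, and for every group $G$ the cross product
$H^*_b(G)\otimes H^*_b(\Lambda)\to H^*_b(G\times\Lambda)$ is an isomorphism.
\end{lemma}
\begin{proof}
The coboundaries are the range of a bounded operator and have finite codimension
in the cocycles, so they are closed. Choose a complement $V^q$ to them in the
$q$-cocycles. The Eilenberg--Zilber maps and homotopies are bounded in each
degree, so $H^*_b(G\times\Lambda)$ is computed by the double complex
$\ell^\infty(G^p\times\Lambda^q)$. By the open mapping theorem, the inclusion of
$C^p_b(G)\otimes V^*$ into this complex is a quasi-isomorphism for each fixed $p$.
\end{proof}

\begin{definition}\label{double}
Let $\cP=(\Gamma_\alpha,\Omega_\alpha)$ be a family of group actions on nonempty
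sets. Write $\Omega^{[p]}$ for the set of $(p+1)$-tuples of distinct points of
$\Omega$. Let
$$C^{p,q}(\cP)\subset
C^q_b\Bigl(\bigsqcup\Gamma_\alpha\ltimes\Omega_\alpha^{[p]}\Bigr)$$
consist of the cochains which are alternating under $\Sym(p+1)$. This is a double
complex. Its differential in the $p$ direction is $\delta=\sum(-1)^kd_k^*$, where
$d_k$ deletes the $k$th point. Let $h^*(\cP)$ be the total cohomology of the
subcomplex formed by the columns $p\ge2$.
\end{definition}

Each row is a bounded product of alternating cochain complexes of sets, and these
are contracted by inserting a base point. So the total cohomology of the whole of
$C^{*,*}(\cP)$ is $H^*_b(\bigsqcup\Gamma_\alpha)$. Projection to the column $p=0$
induces restriction to the point stabilizers.

\section{Groups acting on dense trees}\label{tree_section}

Throughout this section, $\cP=(\Gamma_\alpha,\Omega_\alpha)$ is a nonempty
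countable family of faithful actions of countable groups on countable sets, each
with at least three points. We construct a finitely generated group whose bounded
cohomology in positive degrees is $h^*(\cP)$.

By a {\em tree} we mean a set $T$ with subsets $[x,y]$, for $x,y\in T$, such that
every finite subset of $T$ lies in a {\em finite subtree}. This is a finite set
$S\subset T$ which is the vertex set of a simplicial tree in which $[x,y]\cap S$
is the geodesic from $x$ to $y$, for all $x,y\in S$. Statements about finitely
many points can thus be checked in finite simplicial trees. For example, any
three points have a unique median.

Points $y,z\ne x$ lie in the same {\em branch} at $x$ if $x\notin[y,z]$. For
$p\ne q$ we put $(p,q)=[p,q]\setminus\{p,q\}$. We let $W(p,q)$ be the
intersection of the branch at $p$ containing $q$ with the branch at $q$
containing $p$. It consists of $(p,q)$ and everything that hangs from it.

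\begin{definition}
A tree is {\em coloured} if each point has one of the following types: a
{\em leaf}, with one branch; a {\em cut}, with two branches; or a {\em node of
type $\alpha$}, with a bijection $\kappa_v$ from the set of its branches to
$\Omega_\alpha$. We write $\kappa_v(x)$ for the colour of the branch at the node
$v$ which contains $x$. A nonempty countable coloured tree is {\em generic} if
\begin{enumerate}
\item every branch contains a leaf;
\item for all $x\ne y$ the interval $(x,y)$ contains a cut and, for every
$\alpha$ and all distinct $\omega,\omega'\in\Omega_\alpha$, a node $v$ of type
$\alpha$ with $\kappa_v(x)=\omega$ and $\kappa_v(y)=\omega'$.
\end{enumerate}
\end{definition}

Generic trees exist. Start with two leaves joined by an edge. Repeatedly either
subdivide an edge, by a cut or by a node with two prescribed colours, or attach a
leaf to a node in a colour not yet used there. Only countably many requirements
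arise, so they can all be met in the union.

An {\em isomorphism} of coloured trees is a bijection $g$ which preserves
intervals and types, and whose {\em local action}
$g_v=\kappa_{gv}\circ g\circ\kappa_v^{-1}$ lies in $\Gamma_\alpha$ at each node
$v$ of type $\alpha$. Let $K(T)$ be the group of automorphisms of $T$. A
{\em matching} is a bijection $\sigma:S\to S'$ of finite subtrees, preserving
intervals and types, together with an element $\gamma_v\in\Gamma_\alpha$ for each
node $v\in S$ of type $\alpha$, such that
$$\kappa_{\sigma v}(\sigma x)=\gamma_v\kappa_v(x)\qquad
\text{for all } x\in S\setminus\{v\}.$$

\begin{lemma}\label{homogeneous}
Every matching between finite subtrees of two generic trees extends to an
isomorphism $g$, with $g_v=\gamma_v$ at the nodes of $S$ and $g_v=1$ at all other
nodes.
\end{lemma}
\begin{proof}
Condition (2) supplies infinitely many nodes of each kind in each interval, so it
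survives changing finitely many $\kappa_v$. We may therefore assume that every
$\gamma_v$ is trivial. By the back-and-forth method, it suffices to extend
$\sigma$ over one further point $x$, preserving colours.

In a finite subtree containing $S$ and $x$, let $m$ be the point of the convex
hull of $S$ nearest to $x$. If $m\notin S$, then $m\in(p,q)$ for two adjacent
points $p,q$ of $S$, and (2) provides an image for $m$ in $(\sigma p,\sigma q)$.
So assume $m\in S$ and $x\ne m$. Then $x$ lies in a branch at $m$ which misses
$S$. There is a branch at $\sigma m$ which misses $S'$, of the same colour if $m$
is a node. By (1) and (2), it contains a point $x'$ of the same type as $x$, with
$\kappa_{x'}(\sigma m)=\kappa_x(m)$ if $x$ is a node. Send $x$ to $x'$.
\end{proof}

Fix a generic tree $T$. A {\em half-tree} is a branch at a cut. Automorphisms can
be patched in two ways. First, let $U$ be a half-tree or a set $W(p,q)$, and
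suppose $g\in K(T)$ preserves $U$ and fixes its endpoints. Then $g|_U$, extended
by the identity, is in $K(T)$. Second, any product, finite or infinite, of
automorphisms supported in pairwise disjoint sets of this form is in $K(T)$. This
is because on each finite set it agrees with a finite subproduct, and at each
node at most one factor has nontrivial local action.

\begin{lemma}\label{push}
Let $p,a,b,q$ be distinct points lying in this order on $[p,q]$, where $a$ and
$b$ are cuts. Then there is $j\in K(T)$, supported in $W(p,q)$, such that the
sets $j^nW(a,b)$, $n\in\Z$, are pairwise disjoint.
\end{lemma}
\begin{proof}
Extend the matching $(p,a,q)\mapsto(p,b,q)$, and restrict the result to $W(p,q)$.
The points $j^na$ are strictly monotone along $[p,q]$, and
$j^nW(a,b)=W(j^na,j^{n+1}a)$.
\end{proof}

\begin{lemma}\label{countable}
Every countable subset of $K(T)$ lies in a finitely generated subgroup.
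\end{lemma}
\begin{proof}
For a half-tree $V$, let $K_V$ be the subgroup supported in $V$. Write
$U\Subset V$ if the half-tree $U$ and its endpoint both lie in $V$. By
Lemma~\ref{homogeneous} and patching, $K_V$ acts transitively on such $U$.

Choose cuts $u_1,u_2,u_3$ in three different branches at a node. Let $V_i$ be the
half-tree at $u_i$ containing the node, and $U_i$ the opposite one. We claim that
the three groups $K_{V_i}$ generate $K(T)$. Let $g\in K(T)$, and let $\xi$ be a
leaf. Some $V_i$ contains both $\xi$ and $g\xi$. A cut between $\xi$ and the
median of $\xi,u_i,g^{-1}u_i$ bounds a half-tree $U\ni\xi$ with $U\Subset V_i$
and $gU\Subset V_i$. By transitivity and patching, some $h\in K_{V_i}$ agrees
with $g$ on $U$. Choose $l\ne i$ and $k\in K_{V_i}$ with $kU=U_l$. Then
$kh^{-1}gk^{-1}\in K_{V_l}$, which proves the claim.

It now suffices to treat a countable subset of one group $K_V$. Take a node
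outside $V$, and two cuts in each of two branches at this node which miss $V$.
Lemma~\ref{push}, applied to these four cuts, gives an element $s$, supported in
a half-tree $V'\supset V$, such that the sets $s^nV$ are pairwise disjoint. For
$g\in K_V$ put $\tilde g=\prod_{n\ge0}s^ngs^{-n}$. Then
$g=\tilde gs\tilde g^{-1}s^{-1}$ is a commutator of two elements of $K_{V'}$.

Finally, let $g_1,g_2,\dots$ be any sequence in $K_{V'}$. As above, choose $r$
with the sets $r^nV'$ pairwise disjoint, and put
$$f=\prod_{n\ge1}r^{2^n}g_nr^{-2^n},\qquad f_m=r^{-2^m}fr^{2^m}.$$
For $m\ne n$, the equation $2^a-2^m=2^b-2^n$ forces $a=m$ and $b=n$. So the
supports of $f_m$ and $f_n$ meet only inside $V'$, and
$[g_m,g_n]=[f_m,f_n]\in\langle f,r\rangle$.
\end{proof}

To displace a subgroup, we need its support to stay away from the fixed points
under consideration. In \cite{Calegari} this is achieved by passing to the kernel
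of the endpoint homomorphism. We enlarge the tree instead.

Fix distinct cuts $a_0,b_0$, and let $D=W(a_0,b_0)$, with {\em spine}
$(a_0,b_0)$. For every $x\in T$ and every branch $B$ at $x$, insert a copy
$D_{x,B}$ of $D$, called a {\em collar}. Its spine lies between $x$ and all
points of $B$, including their collars, with the $a_0$ end towards $x$. Call the
resulting coloured tree $T^+$. Every nondegenerate interval of $T^+$ contains a
nondegenerate interval of a collar, so $T^+$ is generic.

Each $g\in K(T)$ extends to $T^+$, taking $D_{x,B}$ to $D_{gx,gB}$ by the
identity of $D$. This embeds $K(T)$ in $K(T^+)$. Note that if $g$ fixes $x$ and
preserves $B$, then it fixes $D_{x,B}$ pointwise.

\begin{lemma}\label{displace}
Let $S\subset T$ be a finite subtree, and let $N<K(T)$ be the subgroup which
fixes each point of $S$ and preserves each branch at such a point. Then $N$ is
displaced by an element $j_S\in K(T^+)$ which also fixes these points and
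preserves these branches.
\end{lemma}
\begin{proof}
The set $T^+\setminus S$ is a disjoint union of pieces of two kinds: the sets
$W(p,q)$ for adjacent $p,q\in S$, and the branches at points $p\in S$ which miss
$S$. The group $N$ preserves each piece, and fixes the collars at points of $S$
pointwise.

In a piece of the first kind, choose cuts $a$ and $b$ on the spines of the
collars at $p$ and $q$. In a piece of the second kind, choose a node $v$ on the
spine of the collar at $p$, a leaf $q$ in a branch at $v$ which misses the spine,
and cuts $a\in(p,v)$ and $b\in(v,q)$. In both cases $W(p,q)$ is contained in the
piece, and every point of the piece moved by $N$ lies in $W(a,b)$.

Apply Lemma~\ref{push} in every piece, and let $j_S$ be the product of the
resulting elements. Every nonzero power of $j_S$ moves the support of $N$ off
itself.
\end{proof}

\begin{construction}\label{group}
By Lemma~\ref{homogeneous} there is an isomorphism $T^+\to T$ with trivial local
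actions. Let $\iota:T\to T$ be its restriction to $T\subset T^+$. Let $T_\infty$
be the quotient of $T\times\Z$ by the relations $(x,n)\sim(\iota x,n+1)$. This is
a generic tree. It is the increasing union of the trees $T_n=T\times\{n\}$, and
$T_{n+1}=T_n^+$.

The groups $K_n=K(T_n)$ form an increasing sequence of subgroups of
$K(T_\infty)$, with union $K_\infty$. The shift $t(x,n)=(x,n+1)$ has trivial
local actions, and $tK_nt^{-1}=K_{n+1}$.

Choose an extension in $K_0$ of each matching in $T_0$, and an element
$j_S\in K_0$ for each finite subtree $S\subset T_{-1}$. By Lemma~\ref{countable}
these countably many elements lie in a finitely generated subgroup $H<K_0$.
Define
$$G(\cP)=\langle H,t\rangle<K(T_\infty).$$
We call any group obtained in this way a {\em tree group}. When $\cP$ consists of
one action we write $G(\Gamma,\Omega)$. The choices made will not matter.
\end{construction}

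\begin{lemma}\label{properties}
The finitely generated group $G=G(\cP)$ has the following properties.
\begin{enumerate}
\item Every matching in $T_\infty$, with its local actions, is induced by an
element of $G$.
\item Let $S\subset T_\infty$ be a finite subtree without cuts. Then the subgroup
$N_S<G$ which fixes $S$ pointwise, with trivial local actions at the nodes of
$S$, is negligible.
\item The action of $G$ on the set $E$ of leaves of $T_\infty$ is faithful and
$2$-transitive. The stabilizers of leaves and of ordered pairs of leaves are
negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
A matching lies in some $T_n$, so it is induced by an element of $t^nHt^{-n}$.
This proves (1).

The subgroup $N_S\cap K_\infty$ is normal in $N_S$ with cyclic quotient. Each of
its finitely generated subgroups lies in $K_{n-1}$ for some $n$ with
$S\subset T_{n-1}$. It is then displaced by $t^nj_{t^{-n}S}t^{-n}$, which belongs
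to $N_S$. This proves (2).

An automorphism fixing every leaf fixes every node, since each node is a median
of leaves. It then fixes every cut, since each cut lies between two leaves and
nodes are dense in that interval. The rest of (3) follows from (1) and (2).
\end{proof}

\begin{theorem}\label{computation}
For every $n\ge1$ there are isomorphisms
$$H^n_b(G(\cP))\;\cong\;h^n(\cP)\;\cong\;
H^n_b\Bigl(\bigsqcup_\alpha G(\Gamma_\alpha,\Omega_\alpha)\Bigr).$$
\end{theorem}
\begin{proof}
{\noindent\bf Step 1:} Reduction to finite trees.

A {\em $p$-shape} is a finite simplicial tree whose leaves are labelled
$0,\dots,p$ and whose other vertices, called nodes, have valence at least three.
Each node has a type $\alpha$ and an injective colouring of its edges by
$\Omega_\alpha$. The only $0$-shape is a point, and the only $1$-shape is an
edge. An isomorphism of leaf-labelled trees is unique if it exists, so we may
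identify isomorphic ones.

The $p$-shapes are the objects of a groupoid $\cT_p$. A morphism keeps the
underlying tree and types, and consists of one element $\gamma_v\in\Gamma_\alpha$
for each node $v$, acting on the colours at $v$. The group $\Sym(p+1)$ acts on
$\cT_p$ by relabelling. There are functors $d_k:\cT_p\to\cT_{p-1}$ which delete
the leaf $k$. If its neighbour $v$ becomes bivalent, then $v$ is suppressed and
$\gamma_v$ is forgotten. As in Definition~\ref{double}, the alternating cochains
form a double complex $B^{p,q}\subset C^q_b(\cT_p)$.

Let $G=G(\cP)$. A tuple of distinct leaves, together with its medians, is a
finite subtree $S$ without cuts, and determines a shape. Recording local actions
gives functors
$$\pi_p:G\ltimes E^{[p]}\to\cT_p$$
which commute with relabelling and with the $d_k$. Every shape occurs: embed its
vertices one at a time, each adjacent to an earlier one, as at the end of the
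proof of Lemma~\ref{homogeneous}. By Lemma~\ref{properties}, $\pi_p$ is full and
its kernels $N_S$ are negligible. So it induces an isomorphism on $H^*_b$, by
Lemma~\ref{mapping}.

Taking alternating parts commutes with cohomology. Hence
$B^{*,*}\to C^{*,*}(G,E)$ is a quasi-isomorphism on each column, and the total
cohomology of $B^{*,*}$ is $H^*_b(G)$.

\vskip 12pt
{\noindent\bf Step 2:} Splitting the complex.

The column $B^{0,*}$ has cohomology only in degree $0$. The column $B^{1,*}$ is
zero, since the transposition acts trivially on $\cT_1$. For $p\ge2$, call a
shape a {\em star} if it has one node, and {\em large} otherwise. The stars form
the groupoid $\bigsqcup\Gamma_\alpha\ltimes\Omega_\alpha^{[p]}$, and deleting a
leaf from a star gives a star or an edge.

In a large shape, call a node {\em outer} if it is adjacent to exactly one other
node. There are at least two outer nodes. A trivalent outer node carries two
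leaves, which we call {\em twins}. Let $\tau$ be a string of morphisms between
large shapes, and let $k<l$ be a pair of twins. Deleting either twin suppresses
their common node. So the strings $d_k\tau$ and $d_l\tau$ differ only by a
relabelling, which is a cycle of sign $(-1)^{l-k-1}$. For alternating $c$, the
two corresponding terms of $\delta c(\tau)$ cancel. Therefore
\begin{equation}\label{twins}
\delta c(\tau)=\sum_{k\text{ not a twin}}(-1)^kc(d_k\tau).
\end{equation}

A leaf which is not a twin is attached either to a node of valence at least four,
or to a trivalent node adjacent to two other nodes. In both cases, deleting it
gives a large shape {\em with the same outer nodes}. In particular the values of
$\delta c$ on large shapes depend only on the values of $c$ on large shapes.

Thus $B^{*,*}$ is the direct sum of three double complexes: the column $B^{0,*}$,
the cochains supported on stars, and the cochains supported on large shapes. The
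total cohomology of the second summand is $h^*(\cP)$, by definition.

\vskip 12pt
{\noindent\bf Step 3:} The third summand is acyclic.

Fix a type $\alpha$ and distinct $\omega_1,\omega_2,\omega_3\in\Omega_\alpha$.
Let $u$ be an outer node of a large shape. Subdivide the edge joining $u$ to
another node by a new node of type $\alpha$, and attach a new leaf there. At the
new node use the colour $\omega_1$ towards $u$, the colour $\omega_2$ towards the
new leaf, and $\omega_3$ on the remaining edge. Label the new leaf $0$, and raise
the other labels by one. Extend morphisms by the identity at the new node. This
defines an operation $s_u$ on strings, which commutes with the face maps of the
nerve.

The twins of $s_u\tau$ are those of $\tau$, and
$$d_0s_u\tau=\tau,\qquad d_{k+1}s_u\tau=s_ud_k\tau
\quad\text{if $k$ is not a twin.}$$
Let $(Rc)(\tau)$ be the average of $c(s_u\tau)$ over the outer nodes $u$ of
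$\tau$. Then $R$ preserves alternating cochains and has norm at most $1$. The
deletions in \eqref{twins} do not change the set of outer nodes, so the two
identities give $R\delta+\delta R=\textnormal{id}$. The rows of the third summand
are therefore exact, and the first isomorphism follows.

\vskip 12pt

For the second isomorphism, let $E_\alpha$ be the set of leaves for
$G(\Gamma_\alpha,\Omega_\alpha)$, and run the same three steps with
$\bigsqcup G(\Gamma_\alpha,\Omega_\alpha)\ltimes E_\alpha^{[p]}$ in place of
$G\ltimes E^{[p]}$. The groupoid $\cT_p$ becomes the disjoint union over $\alpha$
of the groupoids of shapes using only the type $\alpha$. Lemma~\ref{mapping}
applies as before, the stars are unchanged, and $R$ is defined for each $\alpha$
separately, still with norm at most $1$.
\end{proof}

\section{Groups with prescribed bounded cohomology}\label{main_section}

Theorem~\ref{computation} says that $G(\cP)$ behaves like a wedge of the groups
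$G(\Gamma_\alpha,\Omega_\alpha)$. We now use it to build mapping cones.

\begin{construction}
Let $\Lambda$ be a tree group with set of leaves $Y$, and fix $y_0\in Y$. For
$2\le k<\infty$ let $I=\{1,\dots,k\}$ and $\Pi=\Sym(k)$. For $k=\infty$ let
$I=\Z$, and let $\Pi$ be generated by the transpositions and the shift. In each
case $\Pi$ is amenable. Put
$$\Gamma_k(\Lambda)=\Bigl(\bigoplus_I\Lambda\Bigr)\rtimes\Pi.$$
Let $\Omega_k(\Lambda)$ be the set of pairs $(i,f)$, where $i\in I$ and
$f:I\setminus\{i\}\to Y$ equals $y_0$ at all but finitely many places. The group
acts on this set by
$$(\lambda,\pi)\cdot(i,f)=\bigl(\pi i,\;m\mapsto\lambda_mf(\pi^{-1}m)\bigr).$$
The action is faithful and transitive, so we may define the tree group
$$\Sigma_k\Lambda=G\bigl(\Gamma_k(\Lambda),\Omega_k(\Lambda)\bigr).$$
\end{construction}

\begin{lemma}\label{cone}
Let $(\Lambda_\alpha,k_\alpha)$ be a countable family as above, and put
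$\Gamma_\alpha=\Gamma_{k_\alpha}(\Lambda_\alpha)$. For $n\ge1$ there is an exact
sequence
\begin{multline*}
H^n_b\Bigl(\bigsqcup\Gamma_\alpha\Bigr)\xrightarrow{\rho}
H^n_b\Bigl(\bigsqcup\Lambda_\alpha\Bigr)\to
H^{n+1}_b\Bigl(\bigsqcup\Sigma_{k_\alpha}\Lambda_\alpha\Bigr)\\
\to H^{n+1}_b\Bigl(\bigsqcup\Gamma_\alpha\Bigr)\xrightarrow{\rho}
H^{n+1}_b\Bigl(\bigsqcup\Lambda_\alpha\Bigr),
\end{multline*}
where $\rho$ is restriction to the summand with index $1\in I$.
\end{lemma}
\begin{proof}
Let $\cP$ be the corresponding family of actions. We compute the columns $p=0$
and $p=1$ of $C^{*,*}(\cP)$. We omit $\alpha$ from the notation, but apply
Lemma~\ref{mapping} to all $\alpha$ at once.

The stabilizer of $(1,f)$ maps to $\Lambda$ by taking the coordinate with index
$1$, and inclusion of that summand is a section. The kernel is an extension of a
subgroup of $\Pi$ by a direct sum of leaf stabilizers, so it is negligible. Hence
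the column $p=0$ has cohomology $H^*_b(\bigsqcup\Lambda_\alpha)$, and projection
to it induces $\rho$.

Now let $(i,f)$ and $(i',f')$ be distinct points. Some element of $\Gamma$
interchanges them. In the finitely many coordinates $m\ne i,i'$ where $f$ and
$f'$ differ, use $2$-transitivity to interchange $f(m)$ and $f'(m)$. If
$i\ne i'$, also take $\pi=(i\;i')$, and choose $\lambda_i,\lambda_{i'}$ with
$\lambda_if(i')=f'(i)$ and $\lambda_{i'}f'(i)=f(i')$. So orbits of ordered pairs
correspond bijectively to orbits of unordered pairs. We compare their
stabilizers.

\vskip 6pt
{\noindent\bf Case 1:} $i\ne i'$.

In every coordinate at least one of $f,f'$ is defined. So the stabilizer of the
ordered pair meets $\bigoplus_I\Lambda$ in a direct sum of stabilizers of one or
two leaves. This subgroup is negligible, and is coamenable in the stabilizers of
both the ordered and the unordered pair. Both are therefore negligible.

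\vskip 6pt
{\noindent\bf Case 2:} $i=i'$.

Both stabilizers map onto $\Lambda$ by taking the coordinate with index $i$. Both
kernels are negligible, by the argument of Case~1.

\vskip 6pt

By Lemma~\ref{mapping}, the functor from the action groupoid on ordered pairs to
the action groupoid on unordered pairs induces an isomorphism on $H^*_b$. The
cochain complex of the former is the direct sum of that of the latter and the
alternating part $C^{1,*}(\cP)$. Hence the column $p=1$ is acyclic.

The lemma now follows from the long exact sequence of $C^{*,*}(\cP)$ and its
subcomplex $p\ge2$, together with Theorem~\ref{computation}.
\end{proof}

\begin{thmA}
Let $b_2,b_3,\dots$ be non-negative integers. Then there is a finitely generated
group $G$ with $\dim H^n_b(G;\R)=b_n$ for every $n\ge2$.
\end{thmA}
\begin{proof}
{\noindent\bf Case 1:} $b_m=1$ for one value of $m$, and all other $b_n$ vanish.

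We construct a suitable tree group $G_m$, defined by a single action, by
induction on $m$. Let $G_2$ come from the trivial group acting on three points.
The only nonzero column with $p\ge2$ is $p=2$, and it is the cochain complex of
the trivial group. By Theorem~\ref{computation}, $H^2_b(G_2)=\R$, and
$H^n_b(G_2)=0$ for all other $n\ge1$.

For any tree group $\Lambda$ the group $\Gamma_\infty(\Lambda)$ is negligible,
since every finitely generated subgroup of $\bigoplus_\Z\Lambda$ is displaced by
a power of the shift. Lemmas~\ref{negligible} and \ref{cone} give
\begin{equation}\label{suspension}
H^{n+1}_b\Bigl(\bigsqcup\Sigma_\infty\Lambda_\alpha\Bigr)\cong
H^n_b\Bigl(\bigsqcup\Lambda_\alpha\Bigr)\qquad(n\ge1)
\end{equation}
for every countable family of tree groups. So we may take
$G_{m+1}=\Sigma_\infty G_m$.

\vskip 12pt
{\noindent\bf Case 2:} The sequence is arbitrary.

We claim that $H^n_b(\bigsqcup G_{m_\alpha})=0$ for every countable family with
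all $m_\alpha>n\ge1$. This holds for $n=1$. If $n\ge2$, then every $m_\alpha$ is
at least $3$, and by \eqref{suspension} the group in question is
$H^{n-1}_b(\bigsqcup G_{m_\alpha-1})$. The claim follows by induction.

If every $b_n$ is zero, take $G$ trivial. Otherwise let $\cP$ contain $b_m$
copies of the action defining $G_m$, for each $m$, and let $G=G(\cP)$. By
Theorem~\ref{computation}, $H^n_b(G)$ is the $n$th bounded cohomology of the
family consisting of $b_m$ copies of each $G_m$. The subfamily with $m>n$
contributes zero, by the claim. The remaining subfamily is finite, and
contributes $\R^{b_n}$ by Case~1.
\end{proof}

\begin{thmB}
There are finitely generated boundedly acyclic groups $A_2,A_3,\dots$ such that
$H^4_b(\bigoplus A_k;\R)\ne0$ and $H^4_b(\prod A_k;\R)\ne0$. In particular, an
increasing union of boundedly acyclic groups need not be boundedly acyclic.
\end{thmB}
\begin{proof}
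Let $\Lambda=G_3$, and let $x$ generate $H^3_b(\Lambda)$. For $2\le k<\infty$ put
$\Gamma_k=\Gamma_k(\Lambda)$ and $A_k=\Sigma_k\Lambda$.

By Lemma~\ref{Kunneth}, $H^*_b(\Lambda^k)$ is the exterior algebra on the
pullbacks $x_1,\dots,x_k$ of $x$. By transfer, $H^*_b(\Gamma_k)$ is its
subalgebra of $\Sym(k)$-invariants. The $x_i$ have odd degree, so any monomial in
two or more of them is negated by a transposition. The invariants are therefore
spanned by $1$ and $x_1+\dots+x_k$. Hence $\rho:H^*_b(\Gamma_k)\to H^*_b(\Lambda)$
is an isomorphism, and $A_k$ is boundedly acyclic by Lemma~\ref{cone}.

Now consider all $k$ together. A cocycle representing $x$, repeated for each $k$,
defines a class in $H^3_b(\bigsqcup_k\Lambda)$. Suppose this class were the
restriction of a uniformly bounded family of cocycles $c_k$ on the groups
$\Gamma_k$. Then $c_k$ would represent $x_1+\dots+x_k$, whose restriction to the
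diagonal copy of $\Lambda$ is $kx$. This gives $\|c_k\|\ge k\|x\|$. But $\|x\|>0$
by Lemma~\ref{Kunneth}, so the family is not uniformly bounded.

Thus $\rho$ is not surjective for the family, and Lemma~\ref{cone} gives
$H^4_b(\bigsqcup A_k)\ne0$. Each $A_k$ is a retract of both the direct sum and
the direct product, so both have nonzero $H^4_b$, by Lemma~\ref{retract}.
Finally, the direct sum is the increasing union of the groups
$A_2\times\dots\times A_k$, which are boundedly acyclic by Lemma~\ref{Kunneth}.
\end{proof}

\begin{remark}\label{credits}
The group $K(T)$ is a version of the kaleidoscopic groups of \cite{DMW}, where
invariant $2$-cocycles for the local action are already turned into degree two
classes by evaluating them at medians. Theorem~\ref{computation} may be seen as
an exact form of that construction in all degrees. Computing bounded cohomology
from orbits of tuples with boundedly acyclic stabilizers is the method of
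\cite{FLM,MN}, and Bucher and Monod \cite{BM} reduce bounded cochains on a tree
to aligned tuples. Lemma~\ref{countable} combines infinite repetition, as in
\cite{Mather}, with the sparse product trick of \cite{NN,Galvin}. Adjoining the
shift $t$ amounts to an ascending HNN extension, a device used in \cite{FLM2} to
obtain finitely generated boundedly acyclic groups.
\end{remark}

\begin{remark}
We prescribe dimensions only, and not cup products or cohomology with nontrivial
coefficients. Since there are uncountably many sequences $(b_n)$, the groups in
Theorem~A cannot all be finitely presented. We do not know whether they can be
when almost all $b_n$ vanish. Nor do we know whether a directed union of
boundedly acyclic groups can have nonzero $H^3_b$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BM} M. Bucher and N. Monod, {\em The bounded cohomology of
$\mathrm{SL}_2$ over local fields and $S$-arithmetic groups}, Int. Math. Res.
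Not. (2019).

\bibitem{Calegari} D. Calegari, {\em Stable commutator length in subgroups of
$\mathrm{PL}^+(I)$}, Pacific J. Math. {\bf 232} (2007).

\bibitem{CFLM} C. Campagnolo, F. Fournier-Facio, Y. Lodha and M. Moraschini,
{\em An algebraic criterion for the vanishing of bounded cohomology}, preprint
(2023).

\bibitem{DMW} B. Duchesne, N. Monod and P. Wesolek, {\em Kaleidoscopic groups:
permutation groups constructed from dendrite homeomorphisms}, Fund. Math.
{\bf 247} (2019).

\bibitem{FLM} F. Fournier-Facio, C. L\"oh and M. Moraschini, {\em Bounded
cohomology and binate groups}, J. Aust. Math. Soc. {\bf 115} (2023).

\bibitem{FLM2} F. Fournier-Facio, C. L\"oh and M. Moraschini, {\em Bounded
cohomology of finitely generated groups: vanishing, non-vanishing, and
computability}, Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 25} (2024).

\bibitem{Galvin} F. Galvin, {\em Generating countable sets of permutations},
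J. London Math. Soc. {\bf 51} (1995).

\bibitem{Loeh} C. L\"oh, {\em A note on bounded-cohomological dimension of
discrete groups}, J. Math. Soc. Japan {\bf 69} (2017).

\bibitem{Mather} J. Mather, {\em The vanishing of the homology of certain groups
of homeomorphisms}, Topology {\bf 10} (1971).

\bibitem{MM} S. Matsumoto and S. Morita, {\em Bounded cohomology of certain
groups of homeomorphisms}, Proc. Amer. Math. Soc. {\bf 94} (1985).

\bibitem{Monod} N. Monod, {\em Lamplighters and the bounded cohomology of
Thompson's group}, Geom. Funct. Anal. {\bf 32} (2022).

\bibitem{Flatmates} N. Monod, {\em Flatmates and the bounded cohomology of
algebraic groups}, preprint (2024).

\bibitem{MN} N. Monod and S. Nariman, {\em Bounded and unbounded cohomology of
homeomorphism and diffeomorphism groups}, Invent. Math. {\bf 232} (2023).

\bibitem{MP} N. Monod and S. Popa, {\em On co-amenability for groups and von
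Neumann algebras}, C. R. Math. Acad. Sci. Soc. R. Can. {\bf 25} (2003).

\bibitem{MR} M. Moraschini and G. Raptis, {\em Amenability and acyclicity in
bounded cohomology}, Rev. Mat. Iberoam. {\bf 39} (2023).

\bibitem{NN} B. H. Neumann and H. Neumann, {\em Embedding theorems for groups},
J. London Math. Soc. {\bf 34} (1959).

\end{thebibliography}

\end{document}
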